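\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,slashed}

\newcommand{\mb}{\mathbf} \newcommand{\mc}{\mathcal}
\newcommand{\N}{\mathbb N} \newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B} \renewcommand{\S}{\mathbb S}
\newcommand{\M}{\mathbb M} \newcommand{\T}{\mathsf T}
\newcommand{\Lb}{\underline L} \newcommand{\ang}{\slashed\nabla}
\newcommand{\dv}{\operatorname{div}} \newcommand{\wt}{\widetilde}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Wave maps beyond blowup]{Stable blowup and a unique global continuation for supercritical wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
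We study wave maps from $(1+d)$-dimensional Minkowski space into the $d$-sphere, $d\geq3$, without symmetry. We prove that data near those of the explicit self-similar solution lead to a global solution with a single blowup point. It stays close to the self-similar solution everywhere, including the future lightcone of the singularity, and it is of class $C^{(d-1)/2+\omega}$ across the Cauchy horizon. For $d\geq4$ it is the only weak solution that satisfies the local energy inequality. For $d=3$ this can fail, but it is the only such solution that is $C^1$ away from the blowup point. For $d=3$ we also find arbitrarily small smooth perturbations that admit no $C^2$ continuation.
\end{abstract}

\maketitle

\section{Introduction}
\noindent A wave map from $\R^{1,d}$ into the sphere $\S^d\subset\R^{d+1}$ is a solution of
\begin{equation}\label{eq:wm}
\Box U+Q(U,U)U=0,\qquad \Box:=-\partial_t^2+\Delta,\quad Q(f,g):=\partial^\mu f\cdot\partial_\mu g .
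\end{equation}
Regular solutions obey the energy identity $\partial_te[U]=\dv m[U]$, where
\[ e[U]:=\tfrac12\big(|\partial_tU|^2+|\nabla U|^2\big),\qquad m_j[U]:=\partial_tU\cdot\partial_jU. \]
For $d\geq3$ the energy is supercritical, and Eq.~\eqref{eq:wm} has the self-similar solution
\[ U_*(t,x):=\frac{\big(2\sqrt\kappa\,tx,\ \kappa t^2-|x|^2\big)}{\kappa t^2+|x|^2},\qquad\kappa:=d-2, \]
see \cite{Sha88,TurSpe90,BizBie15}. Its data at $t=-1$ are smooth and its gradient blows up at the origin. Everywhere else $U_*$ is smooth, so it comes with its own continuation past the singularity.

Biernat, Donninger, and Sch\"orkhuber \cite{BDS} showed that part of this continuation is stable. They treat co-rotational perturbations of small support for $d=3$. They control the solution in the region $t<b|x|$, centered at the new blowup point, where $b<1$ is fixed before the size of the perturbation. Donninger and Ostermann \cite{DO} extended this to all $d\geq3$. Kadar and Kehrberger \cite{KK} reached an initial piece of the \emph{Cauchy horizon} $t=|x|$. The evolution in the whole future lightcone, posed as an open problem in \cite{DO}, raises two questions.
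\begin{itemize}
\item Does the perturbed solution extend to this cone, and with what regularity?
\item Do the initial data determine the extension?
\end{itemize}
We answer both, in all dimensions $d\geq3$ and without symmetry.

\subsection{Statement of the main results}
We write $z=(t,x)$ and set
\[ \M:=[-1,\infty)\times\R^d,\qquad K:=\{(t,x):t>|x|\}. \]
For a pair $\Theta=(\Lambda,O)$ of a proper orthochronous Lorentz transformation and a rotation of $\R^{d+1}$, let $U_\Theta(z):=OU_*(\Lambda z)$.

\begin{definition}
Fix $\beta\in(0,1]$. By \emph{data} we mean smooth maps $U_0,U_1:\R^d\to\R^{d+1}$ with $|U_0|=1$ and $U_0\cdot U_1=0$ such that
\[ [U_0,U_1]_j:=\sum_{|\alpha|\leq j}\sup_x\,\langle x\rangle^{|\alpha|+\beta}\Big(\big|\partial^\alpha(U_0-U_*(-1,\cdot))\big|+\langle x\rangle\big|\partial^\alpha(U_1-\partial_tU_*(-1,\cdot))\big|\Big) \]
is finite for every $j$.
\end{definition}

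\begin{definition}
A map $U:\M\to\S^d$ with $\partial U\in L^\infty_{\rm loc}([-1,\infty),L^2_{\rm loc}(\R^d))$ is an \emph{admissible solution} with data $(U_0,U_1)$ if Eq.~\eqref{eq:wm} and the local energy inequality
\[ \partial_te[U]\leq\dv m[U] \]
hold for $t>-1$ in the sense of distributions, and $(U,\partial_tU)(t)\to(U_0,U_1)$ in $H^1_{\rm loc}\times L^2_{\rm loc}$ as $t\to-1$ outside a null set.
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\geq3$ and $\beta\in(0,1]$. There exist $k\in\N$ and $\omega\in(0,\frac14)$ such that for every $\epsilon>0$ there is a $\delta>0$ with the following property. For all data with $[U_0,U_1]_k\leq\delta$ there are a point $p$, a pair $\Theta$, and an admissible solution $U$ on $\M$ such that $|p|+\|U_\Theta-U_*\|_{L^\infty}\leq\epsilon$ and the following holds.
\begin{enumerate}
\item $U$ is smooth outside the cone $p+\partial K$, and $U\in C_{\rm loc}^{\frac{d-1}2+\omega}(\M\setminus\{p\})$.
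\item Whenever $z\neq0$ and $p+z\in\M$,
\[ |U(p+z)-U_\Theta(z)|\leq\epsilon|z|^\omega,\qquad |U(p+z)-U_*(z)|\leq\epsilon|z|^{-\omega}. \]
Moreover, $\partial^\alpha[U(p+z)-U_\Theta(z)]=O(|z|^{\omega-|\alpha|})$ as $z\to0$ for $|\alpha|\leq\frac{d-1}2$. In each region $t\leq b|x|$, $b<1$, this holds for all $\alpha$.
\item If $d\geq4$, then $U$ is the only admissible solution with these data.
\item If $d=3$, then $U$ is the only admissible solution with these data in $C^1(\M\setminus\{p\})$.
\end{enumerate}
\end{theorem}

In three dimensions, the class $C^1$ cannot be replaced by Lipschitz maps or by $C^2$.

\begin{theorem}\label{thm:sharp}
Let $d=3$.
\begin{enumerate}
\item The data of $U_*$ have a second admissible solution, which is locally Lipschitz on $\M\setminus\{0\}$.
\item There are a $\mu\in(0,1)$ and co-rotational perturbations of the data of $U_*$, supported in a fixed ball and arbitrarily small in $C^\infty$, for which $p=0$ and
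\[ |(\partial_t-\partial_r)^2U|\simeq(r-t)^{\mu-1},\qquad r=|x|, \]
as $r-t\to0+$ with any fixed value of $t+r>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} builds on the stability of $U_*$ in the backward lightcone. We take this from Donninger and Moscatelli \cite{DM} and state it as Theorem \ref{thm:DM}. The integer $k$ is large, and we do not determine the best $\omega$. The loss of smoothness is proved only for $d=3$ and for particular data. The numerical spectrum in \cite{Biz05} suggests $\mu\approx0.54$, but no numerical input is used.
\end{remark}

\subsection{Discussion}
Theorem \ref{thm:main} removes the restrictions in \cite{BDS} on the region, the dimension, the symmetry, and the support. For $d\geq4$ it provides an open set of data for which every solution blows up and the Cauchy problem still has exactly one global solution.

In view of Theorem \ref{thm:sharp}, we cannot work in Sobolev spaces of high order on slices that cross the horizon. We use one derivative in arbitrary directions and many derivatives along the generators of scalings and Lorentz transformations, which are tangent to the horizon. A single weighted $H^1$ estimate for the linearized equation then covers the horizon, the future lightcone, and infinity.

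For uniqueness, the obstacle is that $|\partial U|\simeq1/t$ is not integrable, so Gronwall's inequality fails after the blowup. We correct the relative energy by an infinitesimal rotation of the sphere. This makes its evolution quadratic in the difference of the two solutions, up to small errors, even when the difference is large. The resulting quadratic form is positive for $d\geq4$. For $d=3$ we test the energy identity with a weight adapted to $U_*$. This shows that a $C^1$ competitor approaches $U_*$ or its mirror image along a sequence of scales. We exclude the mirror image and conclude with the linear theory.

\subsection{Related work}
Co-rotational stability in the backward lightcone goes back to \cite{Don11,DSA,CDX,CDG}. Donninger--Wallauch \cite{DW} lowered the regularity, and Glogi\'c \cite{Glo} treated the whole space up to the blowup time. The symmetry assumption was removed in the backward lightcone in \cite{WKD,DM}.

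The closest earlier result is that of Kadar--Kehrberger \cite{KK}. They solve the co-rotational equation up to a piece of the horizon near the singularity. Their hypotheses on the backward lightcone follow from \cite{BDS} when $d=3$. They also obtain local, non-unique weak extensions across the horizon, discuss its regularity, and sketch how to drop the symmetry. Stability of self-similar solutions for perturbations made \emph{after} the singularity is studied by Bonk--Donninger \cite{BD}, see also Sanwal--Sch\"orkhuber--Wallauch \cite{SSW}.

Weak--strong uniqueness for smooth wave maps is due to Struwe \cite{Str99}, and our uniqueness proof starts from his relative energy method. The use of self-similar profiles to produce non-unique weak solutions is well known \cite{ST94,Ger08,Wid15}, and part (1) of Theorem \ref{thm:sharp} is an instance of it. For the harmonic map heat flow, Biernat--Bizo\'n \cite{BB11} gave evidence that the continuation past generic blowup is unique.

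We use Klainerman's vector fields and null form estimates \cite{Kla86}. Our function spaces are elementary versions of those in \cite{BVW,HV}. The exterior weight in Proposition \ref{prop:lin} serves the same purpose as the weights in \cite{KK}. The damping of high derivatives in Proposition \ref{prop:past} is used in \cite{DM}, and a Casimir operator as in Lemma \ref{lem:q} appears in the mode analysis behind that paper, see \cite{WKD}.

\subsection{Notation}
We write $r=|x|$, $\theta=x/r$, $u=t-r$, $v=t+r$, and
\[ L=\partial_t+\partial_r=2\partial_v,\qquad\Lb=\partial_t-\partial_r=2\partial_u,\qquad N=\kappa t^2+r^2. \]
The spacetime gradient is $\partial$, the angular gradient is $\ang$, and $\bar\partial=(L,\ang)$. Thus
\begin{equation}\label{eq:null}
|Q(f,g)|\lesssim|\bar\partial f||\partial g|+|\partial f||\bar\partial g|.
\end{equation}
The norm $|z|$ is Euclidean, $\B_\varrho$ is the ball of radius $\varrho$ about $0$, $\B=\B_1$, and $\mb n=(0,\dots,0,1)\in\S^d$. Subscripts $t,r,u,v,\tau$ denote derivatives. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

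\section{The evolution before blowup}
\noindent We use the classical Cauchy theory in $H^k\times H^{k-1}$, $k>\frac d2+1$, see \cite{Sog}. It provides local existence, uniqueness in backward lightcones, and persistence of regularity while $\partial U$ is bounded. It also gives Lipschitz dependence on the data in truncated cones where a smooth reference solution exists.

\subsection{Stability in the backward lightcone}
For $t<0$ set
\[ \|\Psi(t)\|_{j,\varrho}:=\|\Psi(t,|t|\,\cdot)\|_{H^j(\B_\varrho)}+|t|\,\|(\partial_t\Psi)(t,|t|\,\cdot)\|_{H^{j-1}(\B_\varrho)}. \]
After a time translation and an isometry of the target, \cite[Theorem 1.1]{DM} gives the following.

\begin{theorem}[Donninger--Moscatelli]\label{thm:DM}
Let $d\geq3$ and $k\geq k_0(d)$. There are $\delta_*,\omega_*,C>0$ and a compact set of parameters $(p,\Theta)$ with the following property. Suppose that smooth data are $\delta_*$-close to those of $U_*$ in $H^k\times H^{k-1}(\B_2)$. Then, for some $(p,\Theta)$ in this set with $p^0>-1$, there is a classical solution $U$ in the closed backward lightcone of $p$ without its vertex, and $\Psi=U(p+\cdot)-U_\Theta$ satisfies
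\[ \|\Psi(t)\|_{k,1}\leq C|t|^{\omega_*},\qquad-1-p^0\leq t<0. \]
\end{theorem}

\begin{lemma}\label{lem:small}
As $[U_0,U_1]_k\to0$, we have $p\to0$, $U_\Theta\to U_*$ in $C^\infty(\{|z|=1\})$, and $\sup_t|t|^{-\omega_*/2}\|\Psi(t)\|_{k,1}\to0$.
\end{lemma}

\begin{proof}
Take a sequence of such data along which $(p,\Theta)\to(p',\Theta')$. The solutions converge to $U_*$ on every truncated backward lightcone that misses $\overline K$. We have $|\partial U_\Theta|\simeq|z|^{-1}$. So Theorem \ref{thm:DM} gives $|\partial U(z)|\lesssim|z-p|^{-1}$ in the backward lightcone of $p$, and the reverse bound for small $|z-p|$, uniformly along the sequence.

The lower bound forces $p'\in\overline K$. If $p'\neq0$, the upper bound would make $\partial U_*(t,0)$ bounded as $t\to0-$. Hence $p'=0$ and $|U_*-U_{\Theta'}|\lesssim|z|^{\omega_*}$ in the backward lightcone. By homogeneity and analyticity, $U_{\Theta'}=U_*$. Consequently, for each $s>0$, $\|\Psi(t)\|_{k,1}\to0$ uniformly in $|t|\geq s$. For $|t|\leq s$ this norm is at most $Cs^{\omega_*/2}|t|^{\omega_*/2}$.
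\end{proof}

We fix $k\geq\max\{k_0,3d+7\}$, large enough for the next proof, and put $\omega_0:=\min\{\omega_*/2,\beta\}$. Let $\epsilon>0$ be small. We write $f=\mc O(\epsilon|z|^a)$ if $|\partial^\alpha f|\leq C_\alpha|z|^{a-|\alpha|}$ for all $\alpha$, where $C_\alpha\leq C(d,\beta)\epsilon$ for $|\alpha|\leq2d+6$.

Replacing $U$ by $U(p+(1+p^0)\,\cdot)$ moves the blowup point to the origin and keeps the initial time. The new data have size $O(\delta+|p|)$ because $\beta\leq1$. By Lemma \ref{lem:small}, for small $\delta$ we may therefore assume until the end of Section \ref{sec:uniq} that
\begin{equation}\label{eq:norm}
p=0,\quad[U_0,U_1]_k\leq\epsilon,\quad U_\Theta-U_*=\mc O(\epsilon),\quad\|\Psi(t)\|_{k,1}\leq\epsilon|t|^{\omega_0}.
\end{equation}

\subsection{Upgrade of the domain and the regularity}

\begin{proposition}\label{prop:past}
There is a $\varrho>1$ such that, for small $\epsilon$, $U$ exists and is smooth in the two regions below, with
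\begin{align*}
U-U_\Theta&=\mc O(\epsilon|z|^{\omega_0})&&\text{on }\M_1:=\{-1\leq t<0,\ r\leq\varrho|t|\},\\
U-U_*&=\mc O(\epsilon|z|^{-\omega_0})&&\text{on }\M_2:=\{0\leq t+1\leq\tfrac12\langle x\rangle\}.
\end{align*}
\end{proposition}

\begin{proof}
For $\varrho\in[1,2]$ and $j\geq k$ let
\[ E_j(t)^2:=|t|^{2j-d}\sum_{|\alpha|=j-1}\int_{\B_{\varrho|t|}}|\partial\partial_x^\alpha\Psi|^2dx. \]
The only term of order $j$ in the equation for $\Box\partial_x^\alpha\Psi$ is $-2Q(U,\partial_x^\alpha\Psi)U$. While $|t||\partial\Psi|\leq1$, it is bounded by $C_0|t|^{-1}|\partial\partial_x^\alpha\Psi|$, where $C_0$ depends only on $d$. In the other terms, all factors but the one of highest order can be put in $L^\infty$, since $j>d+3$. The energy inequality gives
\begin{equation}\label{eq:damp}
|t|E_j'\leq-\big(j-\tfrac d2-C_0\big)E_j+C_j\|\Psi\|_{j-1,\varrho},
\end{equation}
where $C_j$ depends on an upper bound for $\|\Psi\|_{j-1,\varrho}$. We take $k\geq\frac d2+C_0+3$.

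From $\|g\|_{L^2(\B_\varrho\setminus\B)}\lesssim(\varrho-1)^{1/2}\|g\|_{H^1(\B_\varrho)}$ we get, for $\varrho$ near $1$,
\[ \|\Psi\|_{k-1,\varrho}\lesssim\|\Psi\|_{k,1}+(\varrho-1)^{1/2}E_k. \]
We can thus fix $\varrho>1$ such that $|t|E_k'\leq-2E_k+C\epsilon|t|^{\omega_0}$ while $\|\Psi\|_{k,\varrho}$ is below a small constant. A continuity argument yields existence on $\M_1$ and $\|\Psi\|_{k,\varrho}\lesssim\epsilon|t|^{\omega_0}$. Induction in Eq.~\eqref{eq:damp} gives $\|\Psi\|_{j,\varrho}\lesssim_j|t|^{\omega_0}$ for all $j$. The pointwise bounds follow from Sobolev embedding and, for higher time derivatives, from the equation.

The set $\M_2$ misses $\overline K$, so Lipschitz dependence handles its bounded parts. A point $(t,x)\in\M_2$ with $\ell=|x|$ large lies well inside the backward lightcone over the initial ball with center $x$ and radius $\frac34\ell$. After rescaling by $\ell$, the map $U_*$ is uniformly smooth on these cones. The perturbation then has size $O(\epsilon\ell^{-\beta})$ in $H^k\times H^{k-1}$ and $O_j(\ell^{-\beta})$ in $H^j\times H^{j-1}$. Lipschitz dependence and persistence of regularity finish the proof.
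\end{proof}

\section{The linearized equation}

\subsection{Perturbations in a moving frame}
Let $w=(x,\sqrt\kappa\,t)$ and $R:=2ww^T/N-I$. This matrix is symmetric and orthogonal, and $R\mb n=U_*$. We describe maps near $U_*$ by
\begin{equation}\label{eq:frame}
U=R\big(\phi,\sqrt{1-|\phi|^2}\big),\qquad\phi\in\R^d,\quad|\phi|\leq\tfrac12.
\end{equation}
Let $\mc P(\phi)$ consist of the first $d$ components of $R(\Box U+Q(U,U)U)$. Since $\Box U+Q(U,U)U$ is orthogonal to $U$, its length is comparable to $|\mc P(\phi)|$. We have $\mc P(0)=0$ and
\begin{equation}\label{eq:P}
\mc P(\phi)=\Box\phi+|z|^{-2}G_0+|z|^{-1}G_1^\mu\partial_\mu\phi+G_2^{ab}Q(\phi_a,\phi_b),
\end{equation}
where the $G_i$ are smooth functions of $(z/|z|,\phi)$. A computation gives
\[ R\partial_\mu R=\frac2N\big(w\,\partial_\mu w^T-\partial_\mu w\,w^T\big)=\begin{pmatrix}A_\mu&b_\mu\\-b_\mu^T&0\end{pmatrix}, \]
\[ A_0=0,\quad A_j=\frac2N(xe_j^T-e_jx^T),\quad b_0=\frac{2\sqrt\kappa}Nx,\quad b_j=-\frac{2\sqrt\kappa\,t}Ne_j, \]
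where $e_j$ are the unit vectors. In particular,
\[ \lambda_*:=Q(U_*,U_*)=4\kappa(d\,t^2-r^2)/N^2. \]
The linearization of $\mc P$ at $0$ is therefore
\[ \mc L=D^\mu D_\mu+V,\qquad D_\mu=\partial_\mu+A_\mu,\qquad V=\lambda_*-b^\mu b_\mu^T=\frac{4\kappa}{N^2}\big[(d-1)t^2-r^2+xx^T\big]. \]
Note that $A_j$ is antisymmetric and $x^jA_j=0$.

\subsection{Control of the linearized flow}
Fix $b\in(1/\varrho,1)$ and let $\mc D:=\{t\geq-br\}$. Let $\mc T$ be the space of smooth $\R^d$-valued functions on $\R^{1+d}$ that vanish outside $\mc D$ and near the origin.

On $\mc D$ we have $v\simeq|z|$, and both $v$ and $t+br$ are nondecreasing along future causal curves. So for $g\in\mc T$ the equation $\mc L\psi=g$ has a retarded solution $\psi=\mc L^{-1}g\in\mc T$, supported in the causal future of the support of $g$. The singularity of the coefficients plays no role here. Set
\[ \|\psi\|_\gamma^2:=\int|\psi|^2|z|^{-2\gamma-d-1}dz. \]

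\begin{proposition}\label{prop:lin}
There is a $\gamma_0\in(0,\frac14]$ such that, for $|\gamma|\leq\gamma_0$ and $\psi\in\mc T$,
\[ \|\psi\|_\gamma+\big\||z|\partial\psi\big\|_\gamma\lesssim\big\||z|^2\mc L\psi\big\|_\gamma. \]
\end{proposition}

\begin{proof}
Let $a=d-2+2\gamma\geq\frac12$ and $\mc I=\||z|^2\mc L\psi\|_\gamma^2$. In this proof, $e=\frac12\sum_\mu|D_\mu\psi|^2$ and $m_j=\psi_t\cdot D_j\psi$. Then
\begin{equation}\label{eq:linen}
|\partial_te-\dv m|\lesssim\big(|\mc L\psi|+|z|^{-2}|\psi|\big)e^{1/2}.
\end{equation}

\emph{Step 1: the exterior.} On $\mc D\setminus K$ we have $r\simeq v\simeq|z|$, so Eq.~\eqref{eq:linen} also holds with $\wt e=e+\frac12r^{-2}|\psi|^2$ on the left. Let $F=v^{-a}\exp(-nu/v)$ with $n\geq a$. Since $u\leq0$, we have $-F_u=nF/v$ and $-F_v\geq aF/v$. Hence
\[ -F_t\wt e+\nabla F\cdot m=-F_u(\wt e+\theta\cdot m)-F_v(\wt e-\theta\cdot m)\geq\frac Fv\Big(2ae+\frac n2r^{-2}|\psi|^2\Big). \]
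We integrate $\partial_t(F\wt e)-\dv(Fm)$ over $\{u\leq0,\ v\leq T\}$. For a large fixed $n$, the last expression absorbs the term $F|z|^{-2}|\psi|e^{1/2}$. The flux through $v=T$ has a favorable sign. Letting $T\to\infty$, we obtain
\begin{equation}\label{eq:ext}
\int_{\mc D\setminus K}|z|^{-a-1}\wt e\,dz+\int_{\partial K}r^{-a}(\wt e+\theta\cdot m)\,dx\lesssim\mc I .
\end{equation}
Observe that $2(\wt e+\theta\cdot m)\geq|L\psi|^2+r^{-2}|\psi|^2$.

\emph{Step 2: the $L^2$ bound in $K$.} Write $\psi=t^{-(d-1)/2}\xi(\tau,y)$ with $\tau=\log t$ and $y=x/t\in\B$. Then
\[ \xi_{\tau\tau}-2y\cdot\nabla\xi_\tau-d\,\xi_\tau+\mc H\xi=G:=-t^{(d+3)/2}\mc L\psi, \]
\begin{equation}\label{eq:H}
\mc H\xi:=-D_jD_j\xi+\partial_j(y^j\,y\cdot\nabla\xi)+\tfrac{d^2-1}4\xi-V\xi,
\end{equation}
with $A_j$ and $V$ evaluated at $(1,y)$. The operator $\mc H$ is symmetric on $C^\infty(\overline\B)\subset L^2(\B)$, because the boundary terms cancel. So $E=\|\xi_\tau\|^2+(\mc H\xi|\xi)$ satisfies
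\[ E'\leq\mc R:=2\|\xi_\tau\|^2_{L^2(\partial\B)}+2\|G\|\|\xi_\tau\|. \]
Let $\nu=\frac{d-1}2+\gamma$. Since $\xi$ vanishes near $\tau=-\infty$, integration and Hardy's inequality give
\[ \int_{-\infty}^Te^{-2\nu\tau}E\leq\frac1{2\nu}\int_{-\infty}^Te^{-2\nu\tau}\mc R,\qquad\nu^2\int_{-\infty}^Te^{-2\nu\tau}\|\xi\|^2\leq\int_{-\infty}^Te^{-2\nu\tau}\|\xi_\tau\|^2. \]
By Lemma \ref{lem:q}, $\mc H\geq-\nu_0^2$ for some $0\leq\nu_0<\frac{d-1}2$. We choose $\gamma_0<\frac{d-1}2-\nu_0$ and find
\[ \Big(1-\frac{\nu_0^2}{\nu^2}\Big)\int_{-\infty}^Te^{-2\nu\tau}\|\xi_\tau\|^2\leq\frac1{2\nu}\int_{-\infty}^Te^{-2\nu\tau}\mc R. \]
On $\partial\B$ we have $\xi_\tau=t^{(d-1)/2}(tL\psi+\frac{d-1}2\psi)$, so Eq.~\eqref{eq:ext} controls the boundary term in $\mc R$. By Cauchy--Schwarz, $\int e^{-2\nu\tau}\|\xi\|^2d\tau\lesssim\mc I$. This says that $\int_Kt^{-a-3}|\psi|^2dz\lesssim\mc I$.

\emph{Step 3: the gradient in $K$.} Multiply Eq.~\eqref{eq:linen} by $t^{-a}$ and integrate over $K\cap\{t\leq T\}$. The bulk term is $a\int t^{-a-1}e$, and Eq.~\eqref{eq:ext} controls the incoming flux. With Step 2 we get $\int_Kt^{-a-1}e\,dz\lesssim\mc I$.
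\end{proof}

\section{Wave maps beyond the Cauchy horizon}

\subsection{An approximate solution}
On $\M_1\cup\M_2$ let $\phi$ represent $U$ as in Eq.~\eqref{eq:frame}, and let $\phi_\Theta$ represent $U_\Theta$. Choose a cut-off $\chi_1$, homogeneous of degree $0$ and smooth for $z\neq0$, that equals $1$ outside $\mc D$ and vanishes for $t\geq-r/\varrho$. On $\M\setminus\{0\}$ set
\[ \chi_0:=1-(1-\chi_1)\Big(1-\chi\Big(\frac{4(t+1)}{\langle x\rangle}\Big)\Big),\qquad\phi_0:=\chi_0\phi+(1-\chi_0)\chi(|z|)\phi_\Theta. \]
By Proposition \ref{prop:past},
\begin{equation}\label{eq:phi0}
\phi_0-\phi_\Theta=\mc O(\epsilon|z|^{\omega_0})\ \text{ for }|z|\leq1,\qquad\phi_0=\mc O(\epsilon|z|^{-\omega_0})\ \text{ for }|z|\geq1.
\end{equation}
The error $g_0:=\mc P(\phi_0)$ is supported in $\mc D\cap\{t\geq-\frac34\}$. Let $\varpi:=\min\{|z|,|z|^{-1}\}$. Since $\mc P(\phi_\Theta)=\mc P(0)=0$,
\begin{equation}\label{eq:err}
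|\partial^\alpha g_0|\leq C_\alpha\varpi^{\omega_0}|z|^{-2-|\alpha|},\qquad C_\alpha\lesssim\epsilon\ \text{ for }|\alpha|\leq j_0:=2d+4.
\end{equation}
It remains to solve
\[ \mc L\psi=-g_0-\mc N(\psi),\qquad\mc N(\psi):=\mc P(\phi_0+\psi)-\mc P(\phi_0)-\mc L\psi. \]

\subsection{Bounds on the nonlinearity}
Let $Z$ range over the vector fields $t\partial_t+x\cdot\nabla$, $t\partial_i+x_i\partial_t$, and $x_i\partial_l-x_l\partial_i$. We write $Z^I$ for a product of $|I|$ of them. They span the tangent space where $|t|\neq r$. Near $\partial K\setminus\{0\}$, the field $rL$ is a combination of them with smooth coefficients that are homogeneous of degree $0$. For constants $c_Z$ we have
\begin{equation}\label{eq:Z}
\begin{gathered}
{}[\Box,Z]=c_Z\Box,\qquad ZQ(f,g)=Q(Zf,g)+Q(f,Zg)-c_ZQ(f,g),\\
|z||Q(f,g)|\lesssim\sum_Z\big(|Zf||\partial g|+|\partial f||Zg|\big),
\end{gathered}
\end{equation}
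see \cite{Kla86,Sog}.

\begin{definition}
Fix $0<\omega<\min\{\omega_0,\gamma_0\}$. We set $\|f\|:=\|f\|_\omega+\|f\|_{-\omega}$ and
\[ \|\psi\|_{X^j}:=\sum_{|I|\leq j}\Big(\|Z^I\psi\|+\big\||z|\partial Z^I\psi\big\|+\big\||z|^2\Box Z^I\psi\big\|\Big),\qquad\|g\|_{Y^j}:=\sum_{|I|\leq j}\big\||z|^2Z^Ig\big\|. \]
\end{definition}

The commutator $[\mc L,Z^I]$ is a combination of $\Box Z^J$, $|z|^{-1}\partial Z^J$, and $|z|^{-2}Z^J$ with $|J|<|I|$ and bounded coefficients. So Proposition \ref{prop:lin} gives
\begin{equation}\label{eq:linj}
\|\psi\|_{X^j}\leq C\|\mc L\psi\|_{Y^j}+C_j\|\psi\|_{X^{j-1}},\qquad\psi\in\mc T,
\end{equation}
where $C$ is independent of $j$ and the last term is absent for $j=0$.

\begin{lemma}\label{lem:prod}
If $f,g$ are components of functions in $\mc T$, then $|g|+|Zg|\lesssim\varpi^\omega\|g\|_{X^{d+1}}$ and
\[ \Big\||fg|+|z||f\,\partial g|+|z||g\,\partial f|+|z|^2|Q(f,g)|\Big\|\lesssim\|f\|_{X^0}\|g\|_{X^{d+1}}. \]
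\end{lemma}

\begin{proof}
By scaling and summation it suffices to prove unweighted bounds on $\{1\leq|z|\leq2\}$, with the norms on the right taken over a larger annulus. On $\mc D$ and away from $\partial K$, the $X^{d+1}$ norm controls $H^{d+2}\subset W^{1,\infty}$, which is enough.

Near $\partial K$ we use the coordinates $(u,x)$. The $x$-derivatives are then equivalent to $\bar\partial$ and are combinations of the $Z$. Sobolev embedding in $x$ and in $u$ gives
\[ \|g\|_{L^\infty}+\|Zg\|_{L^\infty}+\|\partial g\|_{L^2_uL^\infty_x}\lesssim\|g\|_{X^{d+1}},\qquad\|f\|_{L^\infty_uL^2_x}\lesssim\|f\|_{X^0}. \]
The energy identity for a cut-off of $f$, integrated over $\{u\leq u_0\}$, gives $\|\bar\partial f\|_{L^\infty_uL^2_x}\lesssim\|f\|_{X^0}$. Now apply Eq.~\eqref{eq:null} and H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:N}
Let $\psi,\psi'\in\mc T$ have $X^{j_0}$ norm at most $\sqrt\epsilon$. Then
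\begin{align*}
\|\mc N(\psi)-\mc N(\psi')\|_{Y^{j_0}}&\leq C\sqrt\epsilon\,\|\psi-\psi'\|_{X^{j_0}},\\
\|\mc N(\psi)\|_{Y^j}&\leq C\sqrt\epsilon\,\|\psi\|_{X^j}+C_j\qquad(j>j_0).
\end{align*}
Here $C$ is independent of $j$, and $C_j$ depends on $\phi_0$ and on a bound for $\|\psi\|_{X^{j-1}}$.
\end{lemma}

\begin{proof}
Let $|I|\leq j$ and $j\geq j_0$. By Eqs.~\eqref{eq:P}, \eqref{eq:Z} and Taylor's formula, $|z|^2Z^I(\mc N(\psi)-\mc N(\psi'))$ is bounded by a sum of products of at least two factors. One factor is a component of $Z^J(\psi-\psi')$. The others are components of $Z^J\phi_0$, $Z^J\psi$, or $Z^J\psi'$, and the orders add up to at most $j$. In addition, either one factor may carry a derivative $|z|\partial$, or two factors may be paired in $|z|^2Q$.

We estimate the factors with $\phi_0$ pointwise. Among the rest, we measure one of highest order in $X^0$. The others have order at most $j/2\leq j-d-2$, and we measure them in $X^{d+1}$. If $Q$ does not involve the factor measured in $X^0$, we first use the last bound in Eq.~\eqref{eq:Z}. Lemma \ref{lem:prod} then gives the first estimate.

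For the second one take $\psi'=0$. The norm $\|\psi\|_{X^j}$ is needed only when $j$ vector fields fall on the same $\psi$. These terms form the derivative of $\mc N$ at $\psi$ in the direction $Z^I\psi$. Its $Y^0$ norm is at most $C\sqrt\epsilon\|Z^I\psi\|_{X^0}$.
\end{proof}

\subsection{Construction of the solution}

\begin{proposition}\label{prop:exist}
For small $\epsilon$ there is a $\psi$, supported in $\mc D\cap\{t\geq-\frac34\}$, continuous for $z\neq0$, and smooth outside $\partial K$, such that
\[ |\psi|\lesssim\epsilon\varpi^\omega,\qquad|Z^I\psi|\leq C_I\varpi^\omega\quad\text{for all }I. \]
The map $U$ represented by $\phi_0+\psi$ is an $H^1_{\rm loc}$ solution of Eq.~\eqref{eq:wm} on $\M\setminus\{0\}$.
\end{proposition}

\begin{proof}
For $n\geq1$ let $g_n=(1-\chi(2^n|z|))g_0\in\mc T$. By Eq.~\eqref{eq:err} and $\omega<\omega_0$, the sum $\|g_1\|_{Y^j}+\sum_{n\geq1}\|g_{n+1}-g_n\|_{Y^j}$ is finite for all $j$ and is $O(\epsilon)$ for $j=j_0$. Define
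\[ \psi_1=0,\qquad\psi_{n+1}=-\mc L^{-1}\big(g_n+\mc N(\psi_n)\big)\in\mc T. \]
By Eq.~\eqref{eq:linj} and Lemma \ref{lem:N}, $\|\psi_n\|_{X^{j_0}}\lesssim\epsilon$ and
\[ \|\psi_{n+1}-\psi_n\|_{X^{j_0}}\leq C\|g_n-g_{n-1}\|_{Y^{j_0}}+\tfrac12\|\psi_n-\psi_{n-1}\|_{X^{j_0}}\qquad(n\geq2). \]
So $\psi_n$ converges in $X^{j_0}$ to some $\psi$. If the sequence is bounded in $X^{j-1}$, the same estimates give $\|\psi_{n+1}\|_{X^j}\leq\frac12\|\psi_n\|_{X^j}+C_j$. Thus it is bounded in every $X^j$, under one smallness condition on $\epsilon$.

Lemma \ref{lem:prod} gives continuity and the pointwise bounds. Smoothness follows because the $Z$ span the tangent space on $\mc D\setminus\partial K$. Finally, $\mc P(\phi_0+\psi_n)=g_0-g_n+\mc L(\psi_n-\psi_{n+1})\to0$ in $Y^0$, so we can pass to the limit in Eq.~\eqref{eq:wm}.
\end{proof}

\subsection{Regularity at the horizon}

\begin{proposition}\label{prop:reg}
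Let $\sigma=\frac{d-1}2+\omega$, $n=\lfloor\sigma\rfloor$, and $\Psi=U-U_\Theta$. Then $U\in C^\sigma_{\rm loc}(\M\setminus\{0\})$, and on bounded sets
\begin{equation}\label{eq:reg}
|\partial^\alpha\Psi|\lesssim|z|^{\omega-|\alpha|}\quad(|\alpha|\leq n),\qquad|\partial^\alpha\Psi|\lesssim|z|^{\omega-\sigma}|u|^{\sigma-n-1}\quad(|\alpha|=n+1),
\end{equation}
with constants that may depend on $U$.
\end{proposition}

\begin{proof}
For $|u|\geq r/2$, all derivatives of $\Psi$ are controlled by Eq.~\eqref{eq:phi0} and Proposition \ref{prop:exist}. Let $0<|u|\leq r/2$. Since $U\cdot U_t=0$, Eq.~\eqref{eq:wm} can be written as
\[ \Big(L+\frac{d-1}{2r}+J\Big)U_t=\frac12\Big(L^2U+\frac{d-1}rLU+\slashed\Delta U+|\bar\partial U|^2U\Big),\qquad J:=U(LU)^T-(LU)U^T. \]
Let $\Gamma$ range over $rL$ and the rotations. These fields commute with $rL$ and $\partial_t$. Subtracting the equation for $U_\Theta$ gives
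\begin{equation}\label{eq:transp}
\big(rL+\tfrac{d-1}2+rJ\big)\Psi_t=H.
\end{equation}
Here $H$ is a polynomial in $\Gamma^I\Psi$, $|I|\leq2$, without constant term, whose coefficients are smooth and homogeneous of degree $-1$.

We claim that $|\Gamma^I\partial_t^j\Psi|\lesssim r^{\omega-j}$ for $j\leq n$ and all $I$. This is known for $j=0$. We use induction on $j$ and, for fixed $j$, on $|I|$. Apply $\Gamma^I\partial_t^{j-1}$ to Eq.~\eqref{eq:transp}. The right-hand side and all commutator terms are $O(r^{\omega-j})$ by the induction hypothesis. As $J$ is antisymmetric,
\[ \big|L\big(r^{(d-1)/2}|\Gamma^I\partial_t^j\Psi|\big)\big|\lesssim r^{\sigma-j-1}. \]
We integrate at fixed $(u,\theta)$ from $r=2|u|$, where the quantity in parentheses is $O(|u|^{\sigma-j})$. For $j\leq n$ this proves the claim. For $j=n+1$ and $|I|=0$ it gives $r^{(d-1)/2}|\partial_t^{n+1}\Psi|\lesssim|u|^{\sigma-n-1}$. Eq.~\eqref{eq:reg} follows, and so $\Psi$ is $C^\sigma$ up to the horizon from either side.

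It remains to match the two sides. We know that $\Psi$ is continuous. Let $j\leq n$ and suppose that $\partial_t^i\Psi$ has no jump across $u=0$ for $i<j$. Then neither has $\Gamma^I\partial_t^i\Psi$, because the $\Gamma$ are tangential. So the jump $\varsigma$ of $\partial_t^j\Psi$ solves $(rL+\frac{d-1}2+rJ)\varsigma=0$, and $r^{(d-1)/2}|\varsigma|$ is constant along each generator of the cone. It is $O(r^{\sigma-j})$ as $r\to0$. Hence $\varsigma=0$.
\end{proof}

In particular, $U$ is $C^1$ away from the origin and $|\partial U|\lesssim|z|^{-1}$ near it. Mollification shows that a $C^1$ solution obeys the energy identity. Cutting out the ball $|z|\leq\eta$ produces errors $O(\eta^{d-2})$ in this identity and in Eq.~\eqref{eq:wm}. Thus $U$ is an admissible solution.

\section{Uniqueness of the continuation}\label{sec:uniq}
\noindent Let $\wt U$ be any admissible solution with the same data. We set
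\[ \Phi=\wt U-U,\quad\lambda=Q(U,U),\quad\wt\lambda=Q(\wt U,\wt U),\quad\mc E(t)=\int_{\R^d}e[\Phi](t,x)\,dx. \]
Note that $|\Phi|\leq2$, $2U\cdot\Phi=-|\Phi|^2$, and $\wt\lambda-\lambda=2Q(U,\Phi)+Q(\Phi,\Phi)$.

\subsection{The relative energy}

\begin{lemma}\label{lem:rel}
Away from the origin,
\begin{equation}\label{eq:rel}
\partial_te[\Phi]-\dv m[\Phi]\leq\lambda\Phi\cdot\Phi_t-(\wt\lambda-\lambda)\Phi\cdot U_t,
\end{equation}
with equality where $\wt U$ is $C^1$. The function $\Phi$ vanishes outside $\overline K$, and $\mc E(t)\lesssim t^{d-2}$ for almost every $t\in(0,1]$. If $\Phi=0$ for $t\leq t_1$ and some $t_1>0$, then $\Phi=0$ everywhere.
\end{lemma}

\begin{proof}
We have $\wt U\in H^1_{\rm loc}$, $\Box\wt U\in L^1_{\rm loc}$, $U\in C^1$, and $\Box U\in C^0$. Mollifying both maps therefore justifies
\[ \partial_t\big(\wt U_t\cdot U_t+\nabla\wt U\cdot\nabla U\big)-\dv\big(\wt U_t\cdot\nabla U+U_t\cdot\nabla\wt U\big)=\wt\lambda\wt U\cdot U_t+\lambda U\cdot\wt U_t. \]
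We subtract this from the sum of the energy inequality for $\wt U$ and the energy identity for $U$. Since $U\cdot U_t=\wt U\cdot\wt U_t=0$, this gives Eq.~\eqref{eq:rel}.

In a truncated backward lightcone that avoids the origin, the right-hand side is $O(e[\Phi]+|\Phi|^2)$. Gronwall's inequality yields both vanishing statements. Now $e[\wt U]-e[U]$ is supported in $\overline K$. Its integral over $\R^d$ is nonincreasing and vanishes for $t<0$. Hence $\int_{\B_t}e[\wt U]\leq\int_{\B_t}e[U]\lesssim t^{d-2}$.
\end{proof}

The cubic term $Q(\Phi,\Phi)\,\Phi\cdot U_t$ in Eq.~\eqref{eq:rel} is not small. To remove it, we use the antisymmetric matrix
\begin{equation}\label{eq:Omega}
\Omega:=\partial_tU_*\,U_*^T-U_*\,\partial_tU_*^T=\mb n\mb a^T-\mb a\mb n^T,\qquad\mb a:=\frac{2\sqrt\kappa}N(x,0),
\end{equation}
which satisfies $\Omega U_*=\partial_tU_*$. We multiply $\Box\Phi=-\wt\lambda\Phi-(\wt\lambda-\lambda)U$ by $\Omega\Phi$, which is locally in $H^1\cap L^\infty$ for $t>0$. The result is
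\[ \partial^\mu(\partial_\mu\Phi\cdot\Omega\Phi)=\partial_\mu\Phi\cdot(\partial^\mu\Omega)\Phi+(\wt\lambda-\lambda)\Phi\cdot\Omega U. \]
We add this to Eq.~\eqref{eq:rel} and integrate in $x$. For the \emph{corrected energy}
\[ \mc E_1(t):=\int\Big(e[\Phi]-\tfrac12\lambda_*|\Phi|^2-\Phi_t\cdot\Omega\Phi\Big)dx \]
we obtain, in the sense of distributions on $(0,1)$,
\begin{equation}\label{eq:E1}
\mc E_1'\leq\mc B+C\frac{\epsilon_1}t\mc E,\qquad\mc B:=\int\Big(\partial_\mu\Phi\cdot(\partial^\mu\Omega)\Phi-\tfrac12(\partial_t\lambda_*)|\Phi|^2\Big)dx.
\end{equation}
Here $\epsilon_1(t):=\sup_{\B_t}\big(t^2|\lambda-\lambda_*|+t|U_t-\Omega U|(1+t|\partial U|)\big)$ and $C=C(d)$. Indeed, the remaining terms are $(\lambda-\lambda_*)\Phi\cdot\Phi_t-(\wt\lambda-\lambda)\Phi\cdot(U_t-\Omega U)$. We bound them using $|\Phi|\leq2$ and Poincar\'e's inequality in $H^1_0(\B_t)$.

\subsection{Dimensions $d\geq4$}

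\begin{proposition}\label{prop:d4}
If $d\geq4$ and $\epsilon$ is small, then $\wt U=U$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:coerc} and scaling, $0\leq\mc E_1\lesssim\mc E$ and $\kappa\mc E_1-t\mc B\geq c\,\mc E$ with $c=c(d)>0$. By Eqs.~\eqref{eq:norm} and \eqref{eq:reg}, $\epsilon_1\lesssim\epsilon$ on some interval $(0,t_1)$. For $a<\kappa$ close to $\kappa$, Eq.~\eqref{eq:E1} thus gives
\[ (t^{-a}\mc E_1)'\leq-\tfrac c2t^{-a-1}\mc E\quad\text{on }(0,t_1). \]
By Lemma \ref{lem:rel}, $0\leq t^{-a}\mc E_1\lesssim t^{\kappa-a}\to0$ as $t\to0$. Hence $\mc E=0$ on $(0,t_1)$, and the same lemma gives $\Phi=0$.
\end{proof}

\subsection{Dimension $d=3$}
Assume now that $d=3$ and $\wt U\in C^1(\M\setminus\{0\})$. Then $\Phi$ and $\partial\Phi$ vanish on $\partial K\setminus\{0\}$.

We apply a Lorentz transformation and a rotation to both maps so that $U_\Theta=U_*$. This preserves Eq.~\eqref{eq:reg} and the bound $\int_{K\cap\{t\leq s\}}|\partial\wt U|^2dz\lesssim s^2$. Both maps obey the energy identity in the new frame, so $\int(e[\wt U]-e[U])dx$ is constant for $t>0$. Its mean over $(0,s)$ is $O(s)$. Therefore
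\begin{equation}\label{eq:equal}
\int\big(e[\wt U]-e[U]\big)dx=0,\qquad\mc E(t)\lesssim t\qquad(0<t\leq1).
\end{equation}
Eq.~\eqref{eq:rel} holds with equality, and Eq.~\eqref{eq:E1} holds with $\epsilon_1\lesssim t^\omega$. We work in $K\cap\{t\leq1\}$, where
\[ U_*=(\theta\sin f,\cos f),\qquad f=2\arctan(r/t),\qquad h:=\cos f=\frac{uv}{t^2+r^2}\simeq\frac ut. \]

\begin{lemma}\label{lem:layer}
For $\eta,t\in(0,1]$ and $r<t$,
\[ \int_{u<\eta}|\partial\Phi(t)|^2dx\lesssim\eta,\qquad\int_0^1\!\!\int_{u<\eta}|\bar\partial\Phi|^2dx\,dt\lesssim\eta^2,\qquad\int_{\S^2}|\Phi(t,r\theta)|^2d\theta\lesssim\frac{u^2}{t^2}. \]
\end{lemma}

\begin{proof}
Let $G=e^{-u/\eta}$. From $r^2G\leq\eta\,\partial_r(r^2G)$ we get $\int G|\Phi|^2dx\leq4\eta^2\int G|\Phi_r|^2dx$. The right-hand side of Eq.~\eqref{eq:rel} is $O(t^{-2}|\Phi||\partial\Phi|+t^{-1}|\bar\partial\Phi||\partial\Phi|)$. Hence
\[ \frac d{dt}\int Ge[\Phi]+\frac1{2\eta}\int G|\bar\partial\Phi|^2\leq\frac1{4\eta}\int G|\bar\partial\Phi|^2+\frac{C\eta}{t^2}\int Ge[\Phi]. \]
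The first two bounds follow from Eq.~\eqref{eq:equal} for $t\leq\eta$ and from Gronwall's inequality for $t\geq\eta$. For $r\geq t/2$, the third follows from the first by integrating $\Phi_r$ from the cone. For $r\leq t/2$ it is trivial.
\end{proof}

For a radial weight $G$ we define the bilinear form
\[ \T_G[g_1,g_2]:=-G_u\,Lg_1\cdot Lg_2-G_v\,\Lb g_1\cdot\Lb g_2-G_t\,\ang g_1\cdot\ang g_2. \]
Then $\T_G[g]:=\T_G[g,g]=2(-G_te[g]+\nabla G\cdot m[g])$. We now choose a weight for which $U_*$ is a critical point of $\int\T_G$ among maps into the sphere.

\begin{lemma}\label{lem:F}
There is a smooth radial $F$ on $K$, homogeneous of degree $-1$, such that
\[ F\simeq u^{-1},\quad0<-F_u\lesssim u^{-2},\quad0<-F_v\lesssim u^{-1/2}t^{-3/2},\quad|F_{uv}|\lesssim u^{-2}t^{-1}, \]
and $\T:=\T_F$ satisfies
\begin{equation}\label{eq:crit}
\int\T[U_*,g]\,dz=\int\T[U_*]\,U_*\cdot g\,dz,\qquad g\in C_c^1(K,\R^4).
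\end{equation}
\end{lemma}

\begin{proof}
Let $W=-\frac12rf_t=r^2/(t^2+r^2)$ and $\vartheta=\frac12\log|v/u|$. For $F=|uv|^{\ell/2}Y(\vartheta)$ we have
\begin{equation}\label{eq:Y}
\partial_t(W^2F_t)=\partial_r(W^2F_r)\quad\Longleftrightarrow\quad(W^2Y')'=\ell^2W^2Y.
\end{equation}
In $K$, $W=\sinh^2\vartheta/\cosh2\vartheta$. Thus $W'>0$, and $W'/W=O(e^{-2\vartheta})$ at infinity. Take $\ell=-1$ and the even analytic solution $Y$ with $Y(0)=1$. Then $F$ is smooth on $K$ and $Y,Y'>0$ for $\vartheta>0$. The quotient $q=Y'/Y$ solves
\[ (1-q)'=-(1+q)(1-q)+2qW'/W. \]
Hence $0<1-q\lesssim e^{-\vartheta}$, $q'$ is bounded, and $Y\simeq e^\vartheta$. The stated bounds follow from $F_u=-\frac{1+q}{2u}F$ and $F_v=-\frac{1-q}{2v}F$.

Integration by parts gives $\int\T[U_*,g]=\int\mc A\cdot g$ with
\[ \mc A=-(\Box F)\partial_tU_*-2\partial^\mu F\,\partial_\mu\partial_tU_*+F_t\Box U_*. \]
The part of $\mc A$ orthogonal to $U_*$ is $-(f_t\Box F+2\partial^\mu F\partial_\mu f_t)(\theta\cos f,-\sin f)$, which vanishes by Eq.~\eqref{eq:Y}. So $\mc A$ is a multiple of $U_*$. Taking $g$ parallel to $U_*$ identifies the factor.
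\end{proof}

\begin{lemma}\label{lem:tangent}
There are $s_n\to0$ and $c\in\{0,-2\}$ such that $\Phi(s_n\,\cdot)\to ch\mb n$ in $L^2$ on bounded subsets of $K$.
\end{lemma}

\begin{proof}
Fix $t_0\leq\frac12$. Let $\eta\to0$ and put $\ell=\log(1/\eta)$. Set
\[ \Xi(s)=\int_0^s\chi(\eta s')ds',\qquad G=\chi(t/t_0)\,\Xi(F),\qquad\zeta=\chi(t/t_0)\chi(\eta F)\in C_c^\infty(K). \]
Near $\partial K$ the function $G$ depends only on $t$, and it is constant for small $t$. We test the difference of the two energy identities with $G$ and use Eq.~\eqref{eq:equal}. This gives
\begin{equation}\label{eq:top}
\int\zeta\big(\T[\wt U]-\T[U]\big)=\int\Xi(F)\,\partial_t[\chi(t/t_0)]\big(|\partial\wt U|^2-|\partial U|^2\big)=o(\ell).
\end{equation}
The last step uses $\Xi(F)\lesssim\min\{u^{-1},\eta^{-1}\}$ and the fact that $\partial\Phi\to0$ as $u\to0$, uniformly for $t\in[t_0,2t_0]$.

Recall that $\Psi=U-U_*$, so that $2U_*\cdot\Phi=-|\Phi|^2-2\Psi\cdot\Phi$. We use Eq.~\eqref{eq:crit} with $g=\zeta\Phi$ and with $g=\zeta h^{-1}|\Phi|^2\mb n$, together with Picone's identity $\T[\Phi]-\T[h,|\Phi|^2/h]=h^2\T[\Phi/h]$. The left-hand side of Eq.~\eqref{eq:top} becomes
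\[ \int\zeta h^2\T[\Phi/h]-\int\Big(\T[h,\zeta]\frac{|\Phi|^2}h+2\T[U_*,\zeta]\cdot\Phi\Big)+2\int\zeta\big(\T[\Psi,\Phi]-\T[U_*]\Psi\cdot\Phi\big). \]
Call the last two integrals $I_1$ and $I_2$. By Lemma \ref{lem:layer}, $\int_{\S^2}(|\Phi|+|\Phi|^2/h)d\theta\lesssim u/t$. Also $dz\leq t^2du\,dt\,d\theta$.

In $I_1$, a derivative of $\chi(\eta F)$ produces a coefficient $O(\eta|F_uF_v|/t)=O(u^{-3/2}t^{-5/2})$, supported in $u\simeq\eta$. It contributes at most
\[ C\int_{u\simeq\eta}\int_u^1u^{-1/2}t^{-3/2}dt\,du\lesssim1. \]
A derivative of $\chi(t/t_0)$ produces a coefficient $O_{t_0}(u^{-2})$, supported in $t\simeq t_0$, $u\gtrsim\eta$. There $|\Phi|=o(u)$ as $u\to0$, so it contributes $o(\ell)$.

In $I_2$ we integrate by parts to remove the derivative from $\Phi$. We have $|L\zeta|\lesssim1/t$ and $|\Lb\zeta|\lesssim1/u$. Eq.~\eqref{eq:reg} and the bounds on $Z^I\Psi$ give, for $r\geq t/2$,
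\[ |\Psi|+t|\partial\Psi|+t^2|L^2\Psi|+t^2|\slashed\Delta\Psi|+tu|\Lb^2\Psi|\lesssim t^\omega. \]
So the coefficient of $\Phi$ is $O(u^{-2}t^{\omega-2})$. For $r\leq t/2$ the same holds by homogeneity. Hence
\[ |I_2|\lesssim\int_{\eta\lesssim u\leq1}\frac{du}u\int_0^{2t_0}t^{\omega-1}dt\lesssim t_0^\omega\ell. \]
In summary, with $C$ independent of $t_0$,
\begin{equation}\label{eq:mean}
\int\zeta h^2\T[\Phi/h]\leq Ct_0^\omega\ell+o(\ell).
\end{equation}

For a compact $K'\subset K$, let $I(s):=\int_{sK'}h^2\T[\Phi/h]=\int_{K'}h^2\T[\Phi(s\,\cdot)/h]$. There is an $A=A(K')$ such that $\zeta=1$ on $sK'$ for $A\eta\leq s\leq t_0/A$. By Fubini's theorem and Eq.~\eqref{eq:mean},
\[ \int_{A\eta}^{t_0/A}I(s)\frac{ds}s\lesssim_{K'}t_0^\omega\ell+o(\ell). \]
As $t_0$ is arbitrary, $\liminf_{s\to0}I(s)=0$. The form $\T$ is positive definite on $K$. A diagonal argument thus gives $s_n\to0$ such that $\Phi(s_n\,\cdot)/h$ converges in $L^2_{\rm loc}(K)$ to a constant vector $(c',c)\in\R^3\times\R$. Since $|\Phi|\leq2$, the functions $\Phi(s_n\,\cdot)$ converge in $L^2$ on bounded sets. The constraint $|\wt U|=1$ becomes
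\[ 2\sin f\;\theta\cdot c'+h\,(2c+c^2+|c'|^2)=0, \]
so $c'=0$ and $c\in\{0,-2\}$.
\end{proof}

The value $c=-2$ corresponds to the reflection of $U_*$ in the equator.

\begin{lemma}\label{lem:c}
In Lemma \ref{lem:tangent} we have $c=0$.
\end{lemma}

\begin{proof}
Let $w(u,v)=r\int_{\S^2}\mb n\cdot\Phi\,d\theta$. Then $-4w_{uv}=r\int_{\S^2}\mb n\cdot\Box\Phi\,d\theta$, and $w=o(u)$ as $u\to0$ for fixed $v$. From $\Box\Phi=-\lambda\Phi-(\wt\lambda-\lambda)\wt U$ we get
\[ |\mb n\cdot\Box\Phi|\lesssim t^{-2}|\Phi|+|\bar\partial\Phi||\partial\Phi|+t^{-1}|\partial\Phi|\big(|\Phi|+u/t+t^\omega\big). \]
For $t\geq\eta$, Lemma \ref{lem:layer} and Cauchy--Schwarz give
\[ \int_{0<u<\eta}t^{-1}|\mb n\cdot\Box\Phi|\,dx\lesssim\eta^2t^{-2}+\eta^{1/2}t^{-1}\|\bar\partial\Phi(t)\|_{L^2(u<\eta)}+\eta t^{\omega-1}. \]
We integrate $w_{uv}$ over $(0,\eta)\times(v_1,v_2)$, where $3\eta\leq v_1<v_2\leq1$, and use Lemma \ref{lem:layer} once more. This yields
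\[ \eta^{-1}|w(\eta,v_1)|\lesssim\eta^{-1}|w(\eta,v_2)|+(\eta/v_1)^{1/2}+v_2^\omega. \]
Put $(\eta,v_1)=s_n(u,v)$. Let $n\to\infty$ along a subsequence, and then let $v_2\to0$. We find $|c|\,rh/u\lesssim(u/v)^{1/2}$ for almost all $v\geq3u>0$. Since $rh/u\to1$ as $u/v\to0$, this forces $c=0$.
\end{proof}

\begin{proposition}\label{prop:d3}
If $d=3$ and $\wt U\in C^1(\M\setminus\{0\})$, then $\wt U=U$.
\end{proposition}

\begin{proof}
Let $\mc M(t)=t^{-2}\|\Phi(t)\|_{L^2}^2\lesssim\mc E(t)$. We have $|\mc E_1-\mc E|+t|\mc B|\lesssim\sqrt{\mc M\mc E}$. So Eq.~\eqref{eq:E1} gives
\begin{equation}\label{eq:cacc}
\mc E(t)\lesssim\mc E(s)+\mc M(t)+\int_s^t\big(\sqrt{\mc M\mc E}+\tau^\omega\mc E\big)\frac{d\tau}\tau,\qquad0<s<t\leq1.
\end{equation}
By Lemmas \ref{lem:tangent} and \ref{lem:c}, $\mc M(s_nt)/s_n\to0$ for almost every $t$, along a subsequence. Let $s\to0$ in Eq.~\eqref{eq:cacc}. Since $\mc E\lesssim t$, dominated convergence gives $\liminf_{t\to0}\mc E(t)/t=0$.

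Eq.~\eqref{eq:rel} also gives $|\mc E'|\lesssim\mc E/t$. If $\Phi\neq0$, it follows from this and Lemma \ref{lem:rel} that $\mc E>0$ on $(0,1]$. We can then choose $t_n\to0$ with
\[ \delta_n^2:=\mc E(t_n)/t_n=\min_{t_n\leq t\leq1}\mc E(t)/t\to0. \]
The energy $\mc E^{(n)}$ of $\Phi_n:=\delta_n^{-1}\Phi(t_n\,\cdot)$ satisfies $t\leq\mc E^{(n)}(t)\leq t^C$ on $[1,1/t_n]$. A subsequence of $\Phi_n$ therefore converges on bounded subsets of $\{t>1\}$, weakly in $H^1$ and strongly in $L^2$, to some $\Phi_\infty$ supported in $\overline K$. With $U$, $\wt U$, and $\lambda$ rescaled by $t_n$, we have
\[ 2U\cdot\Phi_n=-\delta_n|\Phi_n|^2,\qquad\Box\Phi_n+\lambda\Phi_n=-\big(2Q(U,\Phi_n)+\delta_nQ(\Phi_n,\Phi_n)\big)\wt U. \]
In the limit, $\Phi_\infty=R(\psi,0)$ with $\mc L\psi=0$ for $t>1$.

The function $\mc L[(1-\chi(t/2))\psi]$ is in $L^2$ and has compact support. We approximate it by elements of $\mc T$. Proposition \ref{prop:lin} with $\gamma=0$ and the uniqueness of retarded solutions give $\int_1^\infty t^{-4}\|\Phi_\infty(t)\|_{L^2}^2dt<\infty$. Now rescale Eq.~\eqref{eq:cacc} with $s=t_n$, multiply by $t^{-2}$, and integrate over $[1,A]$. Absorbing the terms with $\mc E^{(n)}$, we obtain
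\[ \log A\leq\limsup_{n\to\infty}\int_1^At^{-2}\mc E^{(n)}dt\lesssim1+\int_1^\infty t^{-4}\|\Phi_\infty(t)\|_{L^2}^2dt \]
with a constant independent of $A$. This is a contradiction for large $A$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm:main}}
Choose $\delta$ so small that Eq.~\eqref{eq:norm} holds after normalization. The map $U$ from Proposition \ref{prop:exist} agrees with the local solution for $t<-\frac34$, so it has the prescribed data. It is admissible, as noted after Proposition \ref{prop:reg}. Parts (1) and (2) follow from Eq.~\eqref{eq:phi0} and Propositions \ref{prop:exist} and \ref{prop:reg}, once we undo the normalization and shrink $\epsilon$ by a constant factor. Parts (3) and (4) are Propositions \ref{prop:d4} and \ref{prop:d3}.\qed

\subsection{A slowly decaying mode}
Let $d=3$ and $f=2\arg(t+ir)$. A co-rotational map $(\theta\sin(f+\varphi),\cos(f+\varphi))$ solves Eq.~\eqref{eq:wm} if and only if
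\begin{equation}\label{eq:corot}
(\partial_t^2-\partial_r^2)(r\varphi)+r^{-1}\big[\sin(2f+2\varphi)-\sin2f\big]=0.
\end{equation}
For $\varphi=r^\mu g(y)$, $y=t/r$, the linearized equation reads
\begin{equation}\label{eq:mode}
(1-y^2)g''+2\mu yg'+\big(P-\mu(\mu+1)\big)g=0,\qquad P(y):=2\cos2f=2-\frac{16y^2}{(1+y^2)^2}.
\end{equation}
The Frobenius exponents at $y=\pm1$ are $0$ and $1+\mu$. At $-\infty$, solutions behave like $|y|^{\mu+2}$ or $|y|^{\mu-1}$. In the second case, $\varphi/r$ is smooth across the negative $t$-axis.

\begin{lemma}\label{lem:mode}
For some $\mu\in(0,1)$, Eq.~\eqref{eq:mode} has a solution that is analytic on $(-\infty,1)$ and $O(|y|^{\mu-1})$ at $-\infty$, and whose expansion at $y=1$ contains $(1-y)^{1+\mu}$ with a nonzero coefficient.
\end{lemma}

\begin{proof}
The function $r\varphi=W=(1+y^2)^{-1}$ solves the linearized equation, since it comes from time translation. Dividing by it, we see that $Y=(1+y^2)|1-y^2|^{-(1+\mu)/2}g$ solves Eq.~\eqref{eq:Y} with $\ell=1+\mu$. In particular, $W^2YY'$ is strictly increasing in $\vartheta$ for real $g\neq0$. So such a $g$ has at most one zero in $(-1,1)$.

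Let $g_\mu=\sum a_n(1+y)^n$ be the analytic solution at $-1$ with $a_0=\mu(1-\mu)$. As $P(-1)=-2$ and $P'(-1)=0$,
\[ a_1=-\tfrac12(1-\mu)(\mu^2+\mu+2),\qquad a_2=-\tfrac18(\mu^2+\mu+2)(\mu^2-\mu+2). \]
The recursion for $a_{n+1}$, $n\geq2$, has the denominator $2(n+1)(n-\mu)$. Thus $g_\mu$ and $c(\mu):=\lim_{y\to-\infty}|y|^{-\mu-2}g_\mu(y)$ are continuous in $\mu\in[0,1]$.

For $\mu\in\{0,1\}$ we have $g_\mu\sim-(1+y)^{1+\mu}$. The interval $y<-1$ corresponds to $\vartheta<0$, and $Y,Y'\to0$ as $\vartheta\to-\infty$. By Eq.~\eqref{eq:Y}, $Y$ and $W^2Y'$ have the same fixed sign and increase in modulus. Since $W\sim\vartheta^2\sim y^{-2}$ as $y\to-\infty$, we get $|Y|\gtrsim|y|^3$. Hence $c(0)>0>c(1)$, and we fix a zero $\mu\in(0,1)$ of $c$.

Normalize $g(-1)=1$. Then $g'(-1)=-(\mu^2+\mu+2)/(2\mu)<-2$. Differentiating Eq.~\eqref{eq:mode} gives
\[ \big((1-y^2)^{1-\mu}g''\big)'=-(1-y^2)^{-\mu}\big[(P+\mu(1-\mu))g'+P'g\big]. \]
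On $[-1,-\frac12]$ we have $P'\geq0$ and $P\leq P(-\frac12)=-\frac{14}{25}<-\frac14$. So $g''<0$ as long as $g>0$ and $g'<0$. Therefore $g$ has a zero in $(-1,-\frac12)$. If $g$ were analytic at $y=1$, then $g(-y)$ would be a multiple of $g(y)$. This would give a second zero in $(-1,1)$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
For part (1), reverse the sign of the last component of $U_*$ inside $K$. This component vanishes on $\partial K$, so the new map is locally Lipschitz away from the origin. It solves Eq.~\eqref{eq:wm} on both sides of the horizon. The jump conditions for the equation and for the energy identity across a null cone involve only tangential derivatives, which are continuous. The origin is handled by a cut-off, as for $U$.

For part (2), let $\varphi_1=r^\mu g(t/r)$ be the mode from Lemma \ref{lem:mode}.

\emph{Step 1: a solution in $r\leq2|t|$.} As in \cite{BDS}, the function $\widehat\varphi=\varphi/r$ solves a radial wave equation in five space dimensions for $t<0$. Its nonlinearity is smooth and contains no derivatives. With $s=-\log|t|$ and $\mb w(s)=(|t|\widehat\varphi,t^2\widehat\varphi_t)(t,|t|\,\cdot)$, it takes the autonomous form
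\[ \partial_s\mb w=(\mb L_0+\mb L')\mb w+\mb N(\mb w)\quad\text{in }H^j_{\rm rad}\times H^{j-1}_{\rm rad}(\B_2),\quad\B_2\subset\R^5,\quad j\geq6. \]
Here $\mb L_0$ generates the free evolution, the potential term $\mb L'$ is compact, and $\mb N$ is smooth and vanishes to second order at $0$.

For a free wave with data in this space, the derivatives of order at most $2$ are bounded in $L^\infty$, and those of order at most $j$ are bounded in $L^2(\B_{2|t|})$. After rescaling, this shows that the free semigroup is $O(e^{-s})$. So the semigroup $\mb S$ generated by $\mb L_0+\mb L'$ has essential growth bound at most $-1$. Hence, for $\nu<1$, the spectrum of the generator with real part at least $-\nu$ consists of finitely many eigenvalues of finite multiplicity, and $\mb S$ decays faster than $e^{-\nu s}$ on the spectral complement \cite[Sections IV.2 and V.3]{EN}.

Choose $\nu\in(\mu,\min\{1,2\mu\})$ such that no eigenvalue has real part $-\nu$. Let $\mb P$ be the projection for the eigenvalues with larger real part. Since $\mb P$ has finite rank and the spaces for different $j$ are densely nested, its range is independent of $j$ and consists of smooth functions. Let $\mb g$ be the eigenvector given by $\varphi_1$. For small $a>0$, the contraction principle solves
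\[ \mb w(s)=ae^{-\mu s}\mb g+\int_0^s\mb S(s-s')(\mb I-\mb P)\mb N(\mb w(s'))ds'-\int_s^\infty\mb S(s-s')\mb P\mb N(\mb w(s'))ds' \]
in the set $\|\mb w(s)-ae^{-\mu s}\mb g\|\leq ae^{-\nu s}$.

The datum $\mb w(0)$ lies in the range of $\mb P$, so it is smooth and $O(a)$ in every $C^j$. We extend it to a perturbation supported in $\B_3$ with the same bounds and apply Theorem \ref{thm:main}. By uniqueness in lightcones, $U$ agrees with the solution just constructed. That solution blows up at the origin, so $p=0$. Outside $\overline K$, the map $U$ is smooth and co-rotational.

\emph{Step 2: propagation to the horizon.} Let $w=r(\varphi-a\varphi_1)$ in the region $-3v\leq u<0$, $v\leq1$, where $r\simeq v$. On $u=-3v$, Step 1 and the equation give $|\partial^\alpha w|\lesssim v^{1+\nu-|\alpha|}$ for $|\alpha|\leq2$. By Eq.~\eqref{eq:corot},
\begin{equation}\label{eq:w}
4w_{uv}=-r^{-1}\big[\sin(2f+2\varphi)-\sin2f-2a\varphi_1\cos2f\big]=O\big(v^{-2}|w|+v^{\nu-1}\big).
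\end{equation}
For $u_0<0$ and $A\geq1$, let $M$ be the maximum of $v^{-1-\nu}e^{-Au/v}|w|$ over the compact part $u\leq u_0$ of the region. Integrating Eq.~\eqref{eq:w} in $v$ gives $|w_u|\lesssim v^\nu(1+Me^{Au/v})$. Integrating this in $u$ gives $M\lesssim e^{3A}+M/A$. For a large fixed $A$ we conclude, uniformly in $u_0$, that
\[ |w|+v|w_u|\lesssim v^{1+\nu},\qquad|\varphi|+v|\varphi_u|\lesssim v^\mu. \]
Differentiating Eq.~\eqref{eq:w} now gives $|w_{uuv}|\lesssim v^{\nu-2}$, and so $|w_{uu}|\lesssim|u|^{\nu-1}$.

On the other hand, Lemma \ref{lem:mode} shows that $|\partial_u^2(r\varphi_1)|\simeq|u|^{\mu-1}$ as $u\to0-$. Since $\nu>\mu$, we get $|\varphi_{uu}|\simeq|u|^{\mu-1}$ for each fixed $v\leq1$. For $v$ in a compact subset of $[1,\infty)$ and $-1\leq u<0$, Eq.~\eqref{eq:corot} bounds $(r\varphi)_{uv}$, then $\varphi_u$, and then $(r\varphi)_{uuv}$. So the same rate holds for all $v>0$. Finally, $|U_{uu}|=|\varphi_{uu}|+O(1)$.\qed

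\appendix
\section{Two quadratic forms}
\noindent In this appendix $t=1$, $y\in\B$, $\rho=|y|$, and $N=\kappa+\rho^2$.

\begin{lemma}\label{lem:q}
The operator $\mc H$ from Eq.~\eqref{eq:H} satisfies $\mc H\geq-\nu_0^2$ on $C^\infty(\overline\B,\R^d)$ for some $0\leq\nu_0<\frac{d-1}2$.
\end{lemma}

\begin{proof}
Let $d\geq4$. Since $y^jA_j=0$ and $V\leq4\kappa(d-1)/N^2$,
\[ (\mc H\xi|\xi)+\tfrac{(d-1)^2}4\|\xi\|^2\geq\int_\B(1-\rho^2)|\partial_\rho\xi|^2+(d-1)\Big(\frac d2-\frac{4\kappa}{N^2}\Big)|\xi|^2. \]
As $d\kappa\geq8$, the last bracket is $\gtrsim\rho^2$. By Hardy's inequality near the origin, the integral is $\gtrsim\|\xi\|^2$.

For $d=3$ we show that $\mc H\geq0$. We have $\partial_jA_j=0$ and $A_jA_j=-4N^{-2}(\rho^2+yy^T)$. Put $\mc K\xi=y\dv\xi-y^l\nabla\xi_l$ and $c=2\rho^2/N\in[0,1]$. Then
\[ \mc H=\mc H_0+\rho^{-2}(-\Delta_{\S^2}-2c\mc K),\qquad\mc H_0=-\rho^{-2}\partial_\rho\rho^2(1-\rho^2)\partial_\rho+2-\frac{8(1-\rho^2)}{N^2}. \]
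Direct differentiation gives $\mc H_0(1/N)=0$ and $\mc H(y/N)=0$. The first identity implies $(\mc H_0\xi|\xi)=\int(1-\rho^2)N^{-2}|\partial_\rho(N\xi)|^2\geq0$.

Rotations act on vector fields with generators $\mc J_{il}=y_i\partial_l-y_l\partial_i+e_ie_l^T-e_le_i^T$, and they commute with $\mc H$. The Casimir operator is $\mc C=-\sum_{i<l}\mc J_{il}^2=-\Delta_{\S^2}-2\mc K+2$. Its eigenvalues are $j(j+1)$, $j=0,1,\dots$, and its kernel consists of the invariant fields. On their orthogonal complement,
\[ -\Delta_{\S^2}-2c\mc K=(1-c)(-\Delta_{\S^2})+c(\mc C-2)\geq0. \]
An invariant field has the form $\xi=g(\rho)y/N$. For it, $\mc H(y/N)=0$ gives $(\mc H\xi|\xi)=\int(1-\rho^2)\rho^2N^{-2}g'^2\geq0$.
\end{proof}

\begin{lemma}\label{lem:coerc}
Let $d\geq4$. As quadratic forms in $(\Phi,\Phi_t)\in H^1_0(\B)\times L^2(\B)$, we have $\mc E_1\geq0$ and $\kappa\mc E_1-\mc B\gtrsim\mc E$.
\end{lemma}

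\begin{proof}
Let $s=\rho^2$. For $g\in C_c^\infty(\B)$, expand $\int|\nabla g+(a+\frac b{1-s})yg|^2\geq0$. This gives
\[ \int|\nabla g|^2\geq\int\Big(da-a^2s+\frac{b(d-2as)}{1-s}+\frac{b(2-b)s}{(1-s)^2}\Big)g^2. \]
For $(a,b)=(\frac d2,2)$ the weight is at least $\frac{d^2}4+2d\geq3d$. For $d=4$ and $(a,b)=(3,\frac32)$ it equals $18-12s+\frac{3s}4(\frac1{1-s}-2)^2$. Thus, for $g\in H_0^1(\B)$,
\begin{equation}\label{eq:hardy}
\int|\nabla g|^2\geq3d\int g^2,\qquad\int|\nabla g|^2\geq\int(18-12s)g^2\quad\text{if }d=4.
\end{equation}
By Eq.~\eqref{eq:Omega}, $|\Omega\Phi|\leq|\mb a||\Phi|$. Also $\lambda_*+|\mb a|^2=4\kappa d/N^2\leq2d$. Completing the square in $\Phi_t$ shows that $\mc E_1\geq0$.

Next, put $M_0=\Omega-\kappa^{-1}\partial_t\Omega$ and $M_j=\kappa^{-1}\partial_j\Omega$. Then
\[ \tfrac2\kappa(\kappa\mc E_1-\mc B)=\int\sum_\mu|\partial_\mu\Phi-M_\mu\Phi|^2-\big(\lambda_*-\kappa^{-1}\partial_t\lambda_*\big)|\Phi|^2-\sum_\mu|M_\mu\Phi|^2. \]
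With $\|\cdot\|$ the operator norm, we compute
\begin{gather*}
\lambda_*-\frac{\partial_t\lambda_*}\kappa=\frac{4\kappa(d-s)-8d}{N^2}+\frac{16\kappa(d-s)}{N^3},\\
\|M_0\|^2=\frac{4\kappa s}{N^2}\Big(1+\frac2N\Big)^2,\qquad\sum_j\|M_j\|^2=\frac{4d}{\kappa N^2}-\frac{16s}{N^4}.
\end{gather*}
The sum of these three expressions is
\[ \mc V(s)=\frac{4d(\kappa-1)^2}{\kappa N^2}+\frac{16\kappa d}{N^3}+\frac{16(\kappa-1)s}{N^4}. \]
The $M_j$ are antisymmetric, so $|\partial_j\Phi-M_j\Phi|\geq|\partial_jg|$ for $g=|\Phi|$. Hence
\[ \tfrac2\kappa(\kappa\mc E_1-\mc B)\geq\int|\Phi_t-M_0\Phi|^2+|\nabla g|^2-\mc Vg^2. \]
For $d\geq5$ we use that $\mc V$ is decreasing, so that $\mc V\leq4d(d-1)^2/(d-2)^3\leq\frac{64}{27}d<3d$. For $d=4$, the function $\mc V=8N^{-2}+144N^{-3}-32N^{-4}$ is convex with $\mc V(0)=18$ and $\mc V(1)=\frac{472}{81}<6$. So $\mc V<18-12s$ on $(0,1]$.

In both cases, Eq.~\eqref{eq:hardy} shows that $\kappa\mc E_1-\mc B$ is positive on nonzero pairs. By Rellich's theorem, it differs from $\kappa\mc E$ by a weakly sequentially continuous form. It is therefore coercive.
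\end{proof}

\begin{thebibliography}{99}
\bibitem{BVW} D.~Baskin, A.~Vasy, and J.~Wunsch. Asymptotics of radiation fields in asymptotically Minkowski space. \emph{Amer. J. Math.} 137, 2015.
\bibitem{BB11} P.~Biernat and P.~Bizo\'n. Shrinkers, expanders, and the unique continuation beyond generic blowup in the heat flow for harmonic maps between spheres. \emph{Nonlinearity} 24, 2011.
\bibitem{BDS} P.~Biernat, R.~Donninger, and B.~Sch\"orkhuber. Hyperboloidal similarity coordinates and a globally stable blowup profile for supercritical wave maps. \emph{Int. Math. Res. Not.}, 2021. arXiv:1707.09812.
\bibitem{Biz05} P.~Bizo\'n. An unusual eigenvalue problem. \emph{Acta Phys. Polon. B} 36, 2005.
\bibitem{BizBie15} P.~Bizo\'n and P.~Biernat. Generic self-similar blowup for equivariant wave maps and Yang-Mills fields in higher dimensions. \emph{Comm. Math. Phys.} 338, 2015.
\bibitem{BD} A.~Bonk and R.~Donninger. Future stability of large-data wave maps in energy-supercritical dimensions. arXiv:2603.01924.
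\bibitem{CDG} O.~Costin, R.~Donninger, and I.~Glogi\'c. Mode stability of self-similar wave maps in higher dimensions. \emph{Comm. Math. Phys.} 351, 2017.
\bibitem{CDX} O.~Costin, R.~Donninger, and X.~Xia. A proof for the mode stability of a self-similar wave map. \emph{Nonlinearity} 29, 2016.
\bibitem{Don11} R.~Donninger. On stable self-similar blowup for equivariant wave maps. \emph{Comm. Pure Appl. Math.} 64, 2011.
\bibitem{DM} R.~Donninger and F.~Moscatelli. Blowup stability of wave maps without symmetry. arXiv:2601.19516.
\bibitem{DO} R.~Donninger and M.~Ostermann. On stable self-similar blowup for corotational wave maps and equivariant Yang-Mills connections. arXiv:2409.14733.
\bibitem{DSA} R.~Donninger, B.~Sch\"orkhuber, and P.~C.~Aichelburg. On stable self-similar blow up for equivariant wave maps: the linearized problem. \emph{Ann. Henri Poincar\'e} 13, 2012.
\bibitem{DW} R.~Donninger and D.~Wallauch. Optimal blowup stability for three-dimensional wave maps. arXiv:2212.08374.
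\bibitem{EN} K.-J.~Engel and R.~Nagel. \emph{One-parameter semigroups for linear evolution equations}. Springer, 2000.
\bibitem{Ger08} P.~Germain. Besov spaces and self-similar solutions for the wave-map equation. \emph{Comm. Partial Differential Equations} 33, 2008.
\bibitem{Glo} I.~Glogi\'c. Globally stable blowup profile for supercritical wave maps in all dimensions. arXiv:2207.06952.
\bibitem{HV} P.~Hintz and A.~Vasy. Semilinear wave equations on asymptotically de Sitter, Kerr--de Sitter and Minkowski spacetimes. \emph{Anal. PDE} 8, 2015.
\bibitem{KK} I.~Kadar and L.~Kehrberger. A note on exterior stability of isolated singularity formation for nonlinear wave equations. arXiv:2602.03963.
\bibitem{Kla86} S.~Klainerman. The null condition and global existence to nonlinear wave equations. \emph{Lectures in Appl. Math.} 23, 1986.
\bibitem{SSW} A.~Sanwal, B.~Sch\"orkhuber, and D.~Wallauch. Stability of global self-similar solutions to the cubic wave equation and the wave maps equation. arXiv:2607.02493.
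\bibitem{Sha88} J.~Shatah. Weak solutions and development of singularities of the SU(2) $\sigma$-model. \emph{Comm. Pure Appl. Math.} 41, 1988.
\bibitem{ST94} J.~Shatah and A.~S.~Tahvildar-Zadeh. On the Cauchy problem for equivariant wave maps. \emph{Comm. Pure Appl. Math.} 47, 1994.
\bibitem{Sog} C.~D.~Sogge. \emph{Lectures on non-linear wave equations}. International Press, second edition, 2008.
\bibitem{Str99} M.~Struwe. Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality. \emph{Comm. Pure Appl. Math.} 52, 1999.
\bibitem{TurSpe90} N.~Turok and D.~Spergel. Global texture and the microwave background. \emph{Phys. Rev. Lett.} 64, 1990.
\bibitem{WKD} M.~Weissenbacher, H.~Koch, and R.~Donninger. Mode stability of blow-up for wave maps in the absence of symmetry. arXiv:2503.02632.
\bibitem{Wid15} K.~Widmayer. Non-uniqueness of weak solutions to the wave map problem. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32, 2015.
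\end{thebibliography}

\end{document}
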